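\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\mc}{\mathsf{c}}
\newcommand{\md}{\mathsf{d}}
\newcommand{\td}{\tilde{\mathsf{d}}}

\begin{document}

\title{\bf The onset of Ginibre statistics in deformed Ginibre ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

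\begin{abstract}
Add independent complex Gaussian noise of variance $t/N$ to the entries of a deterministic $N\times N$ matrix $X_0$. We determine how much noise produces Ginibre local eigenvalue statistics for every $X_0$. If $\|X_0\|\le1$ and $t\log N\to\gamma$, then at least a fraction $1-1/\gamma$ of the eigenvalues have Ginibre statistics, and this fraction is optimal. When $X_0$ is diagonal with i.i.d.\ entries in the plane, we prove a phase transition from Poisson to Ginibre statistics. It takes place in a window of width $(\log N)^{-2}$, in which a universal family of point processes joins the two. The main tool is a criterion for Ginibre statistics that does not restrict the dimension, the norm of $X_0$ or the size of the noise. It applies, for instance, to sums of Jordan blocks under exponentially small noise.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Non-Hermitian matrices under weak noise}

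Let $X_0$ be a diagonal matrix whose $N$ entries fill the unit disk like a square lattice, and consider
\begin{equation}\label{model}
X=X_0+\sqrt{t/N}\,G ,
\end{equation}
where $G$ has independent standard complex Gaussian entries. First order perturbation theory moves each eigenvalue by about $\sqrt{t/N}$. The mesh of the lattice is of order $N^{-1/2}$, so one might expect the lattice to survive whenever $t\to0$. We shall see that it survives if $t\log N$ tends to a limit below $1$, and does not survive if the limit exceeds $1$. We shall also see that no matrix of norm one, normal or not, resists the noise longer.

The global spectrum of \eqref{model} is well understood. For fixed $t$ it is described by a Brown measure \cite{Sn}, whose density was computed in increasing generality in \cite{Kh,BCC,Zho,BYZ}. The case $t\to0$ serves as a model for rounding errors in eigenvalue computations; see e.g.\ \cite{Sn,GWZ,BPZ}.

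The local spectrum for fixed $t$ is the subject of a program of Liu and Zhang, whose aim is to identify all local statistics of the deformed model. They found a phase transition at the edge for $X_0$ of finite rank \cite{LZ1}, and then treated edges and the bulk for a class of normal matrices $X_0$ \cite{LZ2,LZ3,Zha}. For non-normal deformations see \cite{ASS,CCEJ}. In their proof of bulk universality for i.i.d.\ matrices, Maltsev and Osman \cite{MO} obtained the Ginibre statistics \cite{Gi} for \eqref{model} with $t$ a negative power of $N$. They assume resolvent bounds on $X_0$ modelled on the local laws for i.i.d.\ matrices; see also \cite{Os1,Os2}.

For a general $X_0$ and small $t$, Ginibre statistics may fail. A weakly perturbed Jordan block,Toeplitz matrix or one-dimensional semiclassical operator leads instead to zeros of random analytic functions \cite{SV,BZ,NV}. For diagonal $X_0$ with i.i.d.\ complex entries, the non-Hermitian Rosenzweig--Porter model, De Tomasi and Khaymovich \cite{DK} predicted localization whenever $t$ decays like a power of $N$. This is far from the Hermitian picture, where Dyson Brownian motion reaches local equilibrium at time $1/N$ \cite{KS,LY,SW}.

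The goal of this paper is to locate the onset of Ginibre statistics: for a given matrix and a given point, uniformly over all matrices, and through the critical window of the Rosenzweig--Porter model.

\subsection{Main results}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $R_N^{(k)}$ for the $k$-point correlation function of the eigenvalues of \eqref{model}.

\begin{definition}\label{defbulk}
Let $z_0\in\C$ and $A=X_0-z_0$. We call $z_0$ a \emph{bulk point} if the equation
\begin{equation}\label{saddle}
\frac tN\Tr\,(A^*A+r)^{-1}=1
\end{equation}
has a solution $r>0$, which is then unique. In this case put
\[
K=(A^*A+r)^{-1},\qquad \tK=(AA^*+r)^{-1},\qquad \Theta=KA^*,
\]
and define $a_m\ge0$, the local scale $\ell$ and a number $\alpha\in(0,1]$ by
\begin{equation}\label{am}
a_m^2=r\big\|\tK^{1/2}\Theta^{m-1}K^{1/2}\big\|_2^2+\frac{|\Tr K\Theta^m|^2}{\Tr K^2}\quad(m\ge1),
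\qquad \ell=\frac1{a_1},\qquad \alpha=\ell^2r\Tr K\tK .
\end{equation}
\end{definition}

The expression $a_1^2/(\pi N)$ is the known formula for the Brown density \cite{Zho}, although we shall not use this fact.

\begin{definition}\label{defreg}
A bulk point is \emph{$\eps$-regular} if
\begin{equation}\label{regular}
r\|K\|_2\ge\eps^{-1},\qquad
\sqrt r\,\ell\,\|\tK^{1/2}K^{1/2}\|\le\eps\le\alpha,\qquad
\ell^ma_m\le\eps^{m-1}\quad\text{for all }m\ge2 .
\end{equation}
\end{definition}

Roughly speaking, many singular values of $A$ are drowned by the noise, no single mode carries a visible part of the density, and the density is constant on the scale $\ell$. The inequality $\eps\le\alpha$ keeps $z_0$ away from the edge. Lemma \ref{simple} gives a simpler sufficient condition.

\begin{theorem}\label{thmA}
Given $k\ge1$ and $R,\delta>0$, there is $\eps_0>0$ such that the following holds for all $N$, all $X_0\in\C^{N\times N}$ and all $t>0$. If $z_0$ is $\eps$-regular for some $\eps\le\eps_0$, then for $|\zeta_1|,\dots,|\zeta_k|\le R$,
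\begin{equation}\label{gin}
\bigg|\ell^{2k}R_N^{(k)}(z_0+\ell\zeta_1,\dots,z_0+\ell\zeta_k)
-\det\Big[\frac1\pi e^{\zeta_i\overline{\zeta_j}-\frac12|\zeta_i|^2-\frac12|\zeta_j|^2}\Big]_{i,j=1}^k\bigg|\le\delta .
\end{equation}
\end{theorem}

From now on $X_0$ and $t$ may depend on $N$. We say that \emph{Ginibre statistics hold} on sets $\Omega_N$ of bulk points if, for all $k$ and $R$, the left-hand side of \eqref{gin} tends to zero uniformly in $z_0\in\Omega_N$ and $|\zeta_i|\le R$. The next theorem assumes nothing about $X_0$ except a normalization.

\begin{theorem}\label{thmB}
Let $0<t\le1$ and $t\log N\to\gamma\in[0,\infty]$.

(i) For every sequence $X_0$ with $\|X_0\|\le1$, Ginibre statistics hold on deterministic sets $\Omega_N$ such that
\[
\liminf_{N\to\infty}\frac1N\,\E\,\#\{\text{eigenvalues of $X$ in }\Omega_N\}\ \ge\ 1-\frac1\gamma .
\]

(ii) Let $0<\nu\le1$ and $\nu\gamma<1$. Let $X_0$ be diagonal, with entries the $\lfloor\nu N\rfloor$ points of $h(\mathbb Z+\mathrm i\mathbb Z)$ closest to the origin and otherwise zeros, where $h$ is chosen so that $\|X_0\|=1$. Then for every $\delta>0$ and all lattice points $z_0=z_0(N)$ with $\delta\le|z_0|\le1-\delta$, the eigenvalue point process of $(X-z_0)/h$ converges in probability to $\mathbb Z+\mathrm i\mathbb Z$.
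\end{theorem}

In (ii), $(\nu-o(1))N$ eigenvalues stay frozen on the lattice, so the fraction in (i) is optimal for every $\gamma$. In particular, \emph{Ginibre statistics hold for all but $o(N)$ eigenvalues, whatever the sequence $X_0$ with $\|X_0\|\le 1$, if and only if $t\log N\to\infty$.}

We next describe the transition itself. Let $\varrho$ be a bounded, compactly supported probability density on $\C$ which is continuous at $z_0$, with $\varrho_0=\varrho(z_0)>0$. Put
\begin{equation}\label{lambda}
\lambda_N=\frac1{\pi\varrho_0}\bigg(\int\frac{\varrho(w)\dd^2w}{|w-z_0|^2+(\pi\varrho_0N)^{-1}}-\frac1t\bigg)
=(1+o(1))\log N-\frac1{\pi\varrho_0t}.
\end{equation}

\begin{theorem}\label{thmC}
Let $X_0=\diag(\theta_1,\dots,\theta_N)$, where the $\theta_a$ are i.i.d.\ with density $\varrho$ and independent of $G$. Suppose that $t\to0$ and $\lambda_N\to\lambda\in[-\infty,\infty]$. Then the eigenvalue point process of $\sqrt{\pi\varrho_0N}\,(X-z_0)$ converges in law to a point process $\Xi_\lambda$ whose law depends only on $\lambda$. Moreover:

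(i) $\Xi_{-\infty}$ is the Poisson process of intensity $1/\pi$;

(ii) $\Xi_{+\infty}$ is the Ginibre process, with the kernel in \eqref{gin};

(iii) the law of $\Xi_\lambda$ is weakly continuous in $\lambda\in[-\infty,\infty]$.
\end{theorem}

Thus there are three regimes when $t\log N\to\gamma<\infty$. (I) Where $\pi\gamma\varrho<1$, the statistics are Poisson. (II) Where $\pi\gamma\varrho>1$, they are Ginibre. The two phases can coexist in the spectrum of one matrix, separated by a level curve of $\varrho$. (III) At a given point, the passage from one to the other takes place as $t$ varies by order $(\log N)^{-2}$, through processes that do not depend on $\varrho$.

Non-normal matrices may need far less noise than the worst case. Let $J_p$ be the nilpotent Jordan block of size $p$.

\begin{corollary}\label{jordan}
(i) If $X_0=J_N$, $t\le1$ and $Nt\to\infty$, then Ginibre statistics hold on the unit circle.

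(ii) If $X_0$ is the direct sum of $n$ copies of $J_p$, where $p\ge2$, $t\le\frac12$ and $n\,t^{1/(p-1)}\to\infty$, then Ginibre statistics hold at the origin. This is the case, for example, if $n\to\infty$ and $t=e^{-p}$.
\end{corollary}

Our results concern complex Gaussian noise only. We do not claim that \eqref{regular} is necessary for every $X_0$, and we do not compute the correlation functions of $\Xi_\lambda$ for finite $\lambda$.

The proof of Theorem \ref{thmA} starts from the partial Schur decomposition and the duality formula, as in \cite{LZ1,MO}. The sequential sampling of Schur vectors and the final reduction to a unitary integral follow \cite{MO}. The new difficulty is that $\ell$ may be much larger than $\sqrt r$, so that resolvents cannot be expanded in operator norm. We use a holomorphic normal form instead. Theorem \ref{thmB}(i) rests on a flux identity for the level sets of $r$. For Theorem \ref{thmC} we remove the diagonal entries one at a time, renormalize the noise, and show that the resulting laws form a Cauchy sequence. This use of the Lindeberg method is inspired by the construction of the critical two-dimensional stochastic heat flow \cite{CSZ}, which has a critical window of the same form. As in \cite{BCG}, we regard the characteristic polynomial as a random analytic function.

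Section \ref{sec2} contains the integral representation and the normal form. Section \ref{sec3} analyzes the dual determinant and the Schur vectors. Theorem \ref{thmA}, Theorem \ref{thmB}(i) and Corollary \ref{jordan} are proved in Section \ref{sec4}. Section \ref{sec5} constructs the critical processes and proves Theorems \ref{thmB}(ii) and \ref{thmC}.

\section{Integral representation and normal form}\label{sec2}

\subsection{Notation}

Definitions \ref{defbulk} and \ref{defreg} are compatible with translations and dilations of $X$. In Sections \ref{sec2}, \ref{sec3} and \ref{proofA} we therefore assume that $z_0=0$ and $X=A+G$, so that $\Tr K=1$. We fix $k$, $R$ and points $z_j=\ell\zeta_j$ with $|\zeta_j|\le R$. We assume that $0$ is $\eps$-regular with $\eps$ small; note that $N\ge r^2\|K\|_2^2\ge\eps^{-2}$. Constants may depend on $k$ and $R$, and $o(1)$ refers to $\eps\to0$.

\begin{itemize}
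\item {\bf Scalars.} Put $\omega=\sqrt r$, $s=\|K\|_2$ and $\beta=\ell\Tr(K\Theta)/s$. Then
\[
\alpha+|\beta|^2=1,\qquad 1/r\le\eps s .
\]

\item {\bf Tensor products.} On $\C^n\otimes\C^N$ we write $Y$ for $Y\otimes\mathbb I_N$ and $B$ for $\mathbb I_n\otimes B$.

\item {\bf Compressions.} If $V$ is an $N\times j$ matrix with orthonormal columns, $j\le k$, then $A^V$ is the compression of $A$ to the orthogonal complement $V^\perp$ of these columns. With $A^V_z=A^V-z$ and the same $r$, put
\[
K^V_z=(A_z^{V*}A^V_z+r)^{-1},\qquad \tK^V_z=(A^V_zA_z^{V*}+r)^{-1},\qquad P^V_z=\det(A_z^{V*}A^V_z+r).
\]
The two matrices are extended by zero to $\C^N$. We drop the superscript when $j=0$.

\item {\bf Moment bounds.} For a random matrix $W$, both $W\preceq b$ and $W=O_\preceq(b)$ mean that for every $p$ we have $\E\|W\|^p\le C_pb^p$ whenever $\eps\le\eps_0(p)$.
\end{itemize}

For $\mathbf w=\diag(w_1,\dots,w_n)$ and $Y\in\C^{n\times n}$, let
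\[
M^V(\mathbf w,Y)=\begin{bmatrix}A^V-\mathbf w&-Y^*\\ Y&(A^V-\mathbf w)^*\end{bmatrix},\qquad \mathbf V=\mathbb I_{2n}\otimes V .
\]
When $M=M(\mathbf w,Y)$ is invertible, Jacobi's identity for complementary minors gives
\begin{equation}\label{jacobi}
\det M^V=\det M\,\det(\mathbf V^*M^{-1}\mathbf V).
\end{equation}
For $n=1$ we have $\det M^V(z,\omega)=P_z^V$ and
\begin{equation}\label{inverse}
M(z,\omega)^{-1}=\begin{bmatrix}K_zA_z^*&\omega K_z\\-\omega\tK_z&A_zK_z\end{bmatrix},
\end{equation}
and likewise with superscripts $V$. The inverse of $M^V$, extended by zero, equals $M^{-1}-M^{-1}\mathbf V(\mathbf V^*M^{-1}\mathbf V)^{-1}\mathbf V^*M^{-1}$. Hence
\begin{equation}\label{rank}
K_z^V-K_z\ \text{ and }\ \tK^V_z-\tK_z\ \text{ have rank at most $2k$ and norm at most $1/r$.}
\end{equation}

\subsection{Correlation functions}

Define random orthonormal vectors $v_1,\dots,v_k$ as follows, writing $V_j=(v_1,\dots,v_j)$. Given $V_{j-1}$, the vector $v_j$ is a centered complex Gaussian vector with covariance $K^{V_{j-1}}_{z_j}$, conditioned to have norm one. Let $f_j$ be the density at $1$ of its squared norm before the conditioning. Put $\mathbf z=\diag(z_1,\dots,z_k)$ and let $\Delta(\mathbf z)$ be the Vandermonde determinant.

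\begin{proposition}\label{intrep}
We have
\begin{equation}\label{rep}
R_N^{(k)}(z_1,\dots,z_k)=\frac{|\Delta(\mathbf z)|^2}{\pi^{k+k^2}}\,
\E\bigg[\prod_{j=1}^k\frac{e^rf_j}{P_{z_j}^{V_{j-1}}}\int_{\C^{k\times k}}e^{-\Tr Y^*Y}\det M^{V_k}(\mathbf z,Y)\dd Y\bigg].
\end{equation}
\end{proposition}

\begin{proof}
We use two known formulas. For a unit vector $v$, let $X^v$ be the compression of $X$ to $v^\perp$. The partial Schur decomposition \cite{FK,MO} states that, for $F\ge0$ not depending on the phase of $v$, the sum of $F(z,v,X^v)$ over the eigenvalues $z$ and unit eigenvectors $v$ of $X$ has expectation
\[
\frac1{\pi^{N+1}}\int_\C\int_{\C^N}\delta(\|v\|^2-1)\,e^{-\|A_zv\|^2}\,
\E\big[|\det(A^v+G'-z)|^2F(z,v,A^v+G')\big]\dd v\dd^2z .
\]
Here $G'$ is a standard Gaussian matrix on $v^\perp$. The duality formula (\cite{Gr}, \cite[Corollary 2.5]{LZ1}) states that for every square matrix $B$,
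\begin{equation}\label{duality}
\E\prod_{j=1}^k|\det(B+G-z_j)|^2=\frac1{\pi^{k^2}}\int e^{-\Tr Y^*Y}\det\begin{bmatrix}B-\mathbf z&-Y^*\\Y&(B-\mathbf z)^*\end{bmatrix}\dd Y .
\end{equation}
Apply the first formula $k$ times. The determinants combine into $|\Delta(\mathbf z)|^2$ times the left-hand side of \eqref{duality} with $B=A^{V_k}$. At step $j$ we integrate over $v\in V_{j-1}^\perp$ against
\[
\pi^{-(N-j+1)}\,\delta(\|v\|^2-1)\exp\big(-\|A_{z_j}^{V_{j-1}}v\|^2-r\|v\|^2+r\big)\dd v .
\]
This measure is $e^rf_j/P_{z_j}^{V_{j-1}}$ times the conditional law of $v_j$.
\end{proof}

\subsection{A holomorphic normal form}

Put
\[
\mc=AK^{1/2}=\tK^{1/2}A,\qquad \md=\omega K^{1/2},\qquad \td=\omega\tK^{1/2},\qquad Z_m=\omega\tK^{1/2}\Theta^{m-1}K^{1/2}.
\]
Then
\begin{equation}\label{cd}
\mc^*\mc+\md^2=\mc\mc^*+\td^2=1,\qquad \mc\md=\td\mc,\qquad \Theta=K^{1/2}\mc^*=\mc^*\tK^{1/2}.
\end{equation}
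In particular $\mc,\md,\td$ are contractions and $\Tr(\md\mc^*Z_m)=r\Tr K\Theta^m$. By \eqref{am} and \eqref{regular}, for $m\ge1$,
\begin{equation}\label{Zm}
\|Z_1\|\le\frac\eps\ell,\qquad \|Z_1\|_2^2=\frac\alpha{\ell^2},\qquad
\|Z_m\|_2\le\frac{\eps^{m-1}}{\ell^m},\qquad |\Tr(\md\mc^*Z_m)|\le rs\,\frac{\eps^{m-1}}{\ell^m}.
\end{equation}
The third bound shows that the spectral radius of $\Theta$ is at most $\eps/\ell$. So for $|z|\le R\ell$ we may define
\[
S_z=(1-z\Theta)^{-1}=\sum_{m\ge0}z^m\Theta^m,\qquad L_z=S_zK^{1/2},\qquad \tL_z=\tK^{1/2}S_z,\qquad Z(z)=\sum_{m\ge1}z^mZ_m .
\]

\begin{lemma}\label{normal}
Let $z=\ell\zeta$ with $|\zeta|\le R$, and write $Z=Z(z)$. Then
\begin{gather}
A_zL_z=\mc-\td Z,\quad \omega L_z=\md+\mc^*Z,\quad \tL_zA_z=\mc-Z\md,\quad \omega\tL_z=\td+Z\mc^*,\label{nf1}\\
K_z=L_z(1+Z^*Z)^{-1}L_z^*,\quad \tK_z=\tL_z^*(1+ZZ^*)^{-1}\tL_z,\quad P_z=\frac{\det(1+Z^*Z)}{|\det L_z|^2},\label{nf2}\\
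\|Z\|\le C\eps,\quad\|Z-zZ_1\|_2\le C\eps,\quad \Tr(\md\mc^*Z)=rs\,(\beta\zeta+O(\eps)).\label{nf3}
\end{gather}
Moreover, uniformly in $V$,
\begin{equation}\label{nf4}
\|K^V_z-K\|_2+\|\tK_z^V-\tK\|_2\le C\eps s,\qquad \Tr K_z^V=\Tr\tK_z^V=1+s\big(2\Re(\beta\zeta)+O(\eps)\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $A\Theta=1-r\tK$ and $\Theta A=1-rK$, we have
\[
A_z=A(1-z\Theta)-zr\tK=(1-z\Theta)A-zrK .
\]
Together with $S_z=1+z\Theta S_z$ and $Z=z\omega\tK^{1/2}S_zK^{1/2}$, this gives \eqref{nf1}. By \eqref{cd} it follows that $L_z^*(A_z^*A_z+r)L_z=1+Z^*Z$ and $\tL_z(A_zA_z^*+r)\tL_z^*=1+ZZ^*$, which is \eqref{nf2}. The bounds \eqref{nf3} follow from \eqref{Zm}, and they imply $\|Z\|_2\le C$. From
\[
rK_z=(\md+\mc^*Z)(1+Z^*Z)^{-1}(\md+\mc^*Z)^*
\]
we now get $\|rK_z-\md^2\|_2\le C$ and $r\Tr K_z=r+2\Re\Tr(\md\mc^*Z)+O(1)$. The matrix $\tK_z$ is treated in the same way. Finally use \eqref{rank} and $1/r\le\eps s$.
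\end{proof}

\subsection{Conditioned Gaussian vectors}

\begin{lemma}\label{sphere}
Let $D\ge0$ have the same eigenvalues as some $K_z^V$ with $z=\ell\zeta$, $|\zeta|\le R$. Let $g$ be a standard complex Gaussian vector, and let $\E'$ denote expectation given $g^*Dg=1$.

(i) The density of $g^*Dg$ at $1$ is $(\sqrt{2\pi}\,s)^{-1}\big(e^{-2(\Re\beta\zeta)^2}+o(1)\big)$, uniformly in $V$ and $\zeta$.

(ii) For every matrix $B$ and $p\ge1$, we have $\E'|g^*Bg-\Tr B|^p\le C_p\|B\|_2^p$ and $\E'\|Bg\|^p\le C_p\|B\|_2^p$.

(iii) If $B\ge0$, $p\ge 1$ and $\Tr B\ge(2p+2)\|B\|>0$, then $\E'(g^*Bg)^{-p}\le C_p(\Tr B)^{-p}$.
\end{lemma}

\begin{proof}
We have $\|D\|\le\eps s$ and $\|D\|_2=s(1+O(\eps))$. Hence the characteristic function of $(g^*Dg-\Tr D)/s$ at $u$ tends to $e^{-u^2/2}$. By concavity of the logarithm, its modulus is
\[
\det(1+u^2D^2/s^2)^{-1/2}\le(1+\eps^2u^2)^{-1/(4\eps^2)}\le(1+u^2/4)^{-1}.
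\]
Fourier inversion and \eqref{nf4} give (i). If $g$ has instead a covariance $\Sigma\ge b>0$, then the eigenvalues of $\Sigma^{1/2}D\Sigma^{1/2}$ dominate those of $bD$, and the same bound shows that the density of $g^*Dg$ is at most $C/(bs)$. Taking $\Sigma=(1+H)^{-1}$ and using (i), we get for Hermitian $H>-1$
\[
\E'e^{-g^*Hg}\le C\,(1+\|H\|)\det(1+H)^{-1}.
\]
For Hermitian $B$, the choice $H=\pm B/(2\|B\|_2)$ bounds an exponential moment of $|g^*Bg-\Tr B|/\|B\|_2$. This gives the first bound in (ii), and the second is the first applied to $B^*B$. For (iii), take $H=uB$ with $u>0$. Then $\E'e^{-ug^*Bg}\le C(1+u\|B\|)^{1-\Tr B/\|B\|}$. Multiply by $u^{p-1}$ and integrate over $u$.
\end{proof}

\section{The dual determinant}\label{sec3}

We use polar coordinates $Y=\omega y$ for $Y\in\C^{n\times n}$, $n\le k$, where
\begin{equation}\label{polar}
y=u(1+\eta)^{1/2},\qquad \eta=\frac h{rs},\qquad u\in\mathcal U(n),\qquad h=h^*>-rs .
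\end{equation}
Thus $Y^*Y=r+h/s$ and $\|\eta\|\le\eps\|h\|$.

\subsection{Scaling limit and tail bound}

\begin{lemma}\label{dualdet}
Let $n=k$ and $\zeta=\diag(\zeta_1,\dots,\zeta_k)$.

(i) Uniformly in $u$ and in bounded $h$,
\begin{multline*}
\frac{e^{kr-\Tr Y^*Y}\det M(\mathbf z,Y)}{\prod_jP_{z_j}}\\
=\exp\Big\{-\tfrac12\Tr h^2+\Tr h(\beta\zeta+\bar\beta u^*\bar\zeta u)+\alpha\Tr(u^*\bar\zeta u\zeta)-\alpha\Tr\bar\zeta\zeta+O(\eps)\Big\}.
\end{multline*}

(ii) For all $u$, $h$ and $V$, we have $e^{kr-\Tr Y^*Y}|\det M^V(\mathbf z,Y)|\le Ce^{-\|h\|_2}\prod_jP^V_{z_j}$.
\end{lemma}

\begin{proof}
(i) We first factorize $M(\mathbf w,Y)$ for any $n\le k$ and $|w_i|\le R\ell$. Let $\mathbf L$, $\widetilde{\mathbf L}$ and $\mathbf Z$ be the direct sums of the $L_{w_i}$, $\tL_{w_i}$ and $Z(w_i)$. By \eqref{nf1},
\begin{equation}\label{factor}
M(\mathbf w,Y)\diag(\mathbf L,\widetilde{\mathbf L}^*)=M_0+M_1\mathcal Z,\qquad \mathcal Z=\diag(\mathbf Z,\mathbf Z^*),
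\end{equation}
where
\[
M_0=\begin{bmatrix}\mc&-y^*\td\\ y\md&\mc^*\end{bmatrix},\qquad M_1=\begin{bmatrix}-\td&-y^*\mc\\y\mc^*&-\md\end{bmatrix}.
\]
With $\tilde\eta=u\eta u^*$, the relations \eqref{cd} give
\begin{equation}\label{DB}
\mathcal D:=M_0^*M_0=\begin{bmatrix}1+\eta\md^2&0\\0&1+\tilde\eta\td^2\end{bmatrix},\qquad
\mathcal B:=M_0^*M_1=\begin{bmatrix}\eta\md\mc^*&-y^*\\y&\tilde\eta\mc\md\end{bmatrix}.
\end{equation}
So the matrix in \eqref{factor} equals $M_0(1+\mathcal E)$ with $\mathcal E=\mathcal D^{-1}\mathcal B\mathcal Z$. For bounded $h$ we have $\|\mathcal E\|\le C\eps$ and $\|\mathcal E\|_2\le C$.

Since $\det M(0,Y)=\det(A^*A+Y^*Y)$, the case $\mathbf w=0$ of \eqref{factor} gives $\det M_0=\det(1+\eta\md^2)$. We have $\Tr\md^2=r$ and $\Tr\md^4=r^2s^2$, so
\[
\log\det M_0=s^{-1}\Tr h-\tfrac12\Tr h^2+O(\eps).
\]
Now take $\mathbf w=\mathbf z$. Dropping $\mathcal D^{-1}$ changes $\Tr\mathcal E$ by $O(\|\eta\|^2\|\md^2\|_2\|\mathcal Z\|_2)=O(\eps)$. Hence, by \eqref{Zm} and \eqref{nf3},
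\[
\Tr\mathcal E=\Tr h(\beta\zeta+\bar\beta u^*\bar\zeta u)+O(\eps),\qquad
-\tfrac12\Tr\mathcal E^2=\alpha\Tr(u^*\bar\zeta u\zeta)+O(\eps).
\]
The remaining terms of $\log\det(1+\mathcal E)$ are $O(\|\mathcal E\|\|\mathcal E\|_2^2)=O(\eps)$. Finally $\det\tL_z=\det L_z$, and $|\det L_{z_j}|^2P_{z_j}=\exp(\alpha|\zeta_j|^2+O(\eps))$ by \eqref{nf2}.

(ii) As in \cite{LZ1}, we apply the Hadamard--Fischer inequality to the two block columns. It gives
\[
|\det M^V|^2\le\prod_j(P^V_{z_j})^2\cdot\det(1+H)\det(1+\widetilde H),\qquad H=s^{-1}\mathbf K^{1/2}h\mathbf K^{1/2},\quad \mathbf K=\bigoplus_jK^V_{z_j},
\]
where $\widetilde H$ is defined likewise from $\tK^V_{z_j}$ and $uhu^*$. Put $b=\|h\|_2$. By \eqref{nf4},
\[
\Tr H\le s^{-1}\Tr h+Cb,\qquad \Tr H^2=s^{-2}\sum_{i,j}|h_{ij}|^2\Tr K^V_{z_i}K^V_{z_j}\ge\frac{b^2}2,\qquad \|H\|\le\eps b .
\]
For $-1<x\le\eps b$ we have $\log(1+x)\le x-x^2/(2+2\eps b)$. Therefore, for small $\eps$,
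\[
\log\det(1+H)-s^{-1}\Tr h\le Cb-\frac{b^2}{4(1+\eps b)}\le C'-b .
\]
The same holds for $\widetilde H$.
\end{proof}

\subsection{The Schur vectors}

Call a random $N\times j$ matrix $V$, $j\le k$, \emph{good} if
\begin{equation}\label{good}
V=\Theta VT+K^{1/2}(g+\xi),
\end{equation}
where $T$ is a random upper triangular matrix with diagonal $z_1,\dots,z_j$, and $g,\xi$ are random $N\times j$ matrices, such that
\[
T\preceq\ell,\qquad\xi\preceq1,\qquad g^*Bg-(\Tr B)\,\mathbb I_j\preceq\|B\|_2\quad\text{uniformly in deterministic }B .
\]

\begin{lemma}\label{forms}
Let $V$ be good, $n\le k$ and $|w_i|\le R\ell$, and let $Y$ be as in \eqref{polar} with $h$ bounded. Then
\[
\mathcal G:=\begin{bmatrix}s^{-1}&0\\0&\omega\ell\end{bmatrix}\mathbf V^*M(\mathbf w,Y)^{-1}\mathbf V\begin{bmatrix}\ell&0\\0&(\omega s)^{-1}\end{bmatrix}
=\begin{bmatrix}\beta&u^*\\-\alpha u&\bar\beta\end{bmatrix}\otimes\mathbb I_j+O_\preceq(\eps).
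\]
In particular, $(\ell/s)^{2nj}\det(\mathbf V^*M^{-1}\mathbf V)=\det\mathcal G=1+O_\preceq(\eps)$.
\end{lemma}

\begin{proof}
{\bf Step 1: Quadratic forms in $V$.} Put $x=g+\xi$, so that $Bg,Bx\preceq\|B\|_2$ for deterministic $B$. Split $T$ into its diagonal and strictly upper triangular parts. Every product containing $k$ factors of the latter vanishes, so $\|T^m\|\le((R+1)\ell)^m\Lambda$ for all $m$, with $\Lambda\preceq1$. Iterating \eqref{good} gives $V=\sum_{m\ge0}\Theta^mK^{1/2}xT^m$. For $|z|\le R\ell$, \eqref{cd} and \eqref{Zm} yield
\begin{align}
\omega V&=\md x+\mc^*\sum_{m\ge1}Z_mxT^m=\md g+O_\preceq(1),\label{f1}\\
\td V&=\sum_{m\ge0}Z_{m+1}xT^m=Z_1g+O_\preceq(\eps/\ell),\label{f2}\\
Z(z)\mc^*V&=\sum_{a\ge1,\,m\ge0}z^aZ_{a+m+1}xT^m\preceq\eps/\ell .\label{f3}
\end{align}
We have $\Tr\md^4=r^2s^2$, $\|\md^4\|_2\le rs$, $\|Z(z)\|_2\le C$ and $\|Z_1^*Z_1\|_2\le\eps/\ell^2$. So \eqref{f1} and \eqref{f2} imply
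\begin{equation}\label{f4}
\frac{V^*\md^2V}{rs^2}=1+O_\preceq(\eps),\qquad \ell^2V^*\td^2V=\alpha+O_\preceq(\eps),\qquad \frac{Z(z)^*\mc V}{\omega s}\preceq\frac1{rs}\le\eps .
\end{equation}
Next,
\[
rV^*S_z\Theta V=(\omega V)^*\mc^*\sum_{a,m\ge0}z^aZ_{a+m+1}xT^m .
\]
We make three replacements: $\omega V$ by $\md g$, then $x$ by $g$, then $g^*\md\mc^*Z_qg$ by $\Tr(\md\mc^*Z_q)$. Each costs $O_\preceq(1/\ell)$; for the second, use $Z_q^*\mc\md g\preceq\|Z_q\|_2$. After this, the term $a=m=0$ equals $rs\beta/\ell$ and the others sum to $O_\preceq(\eps rs/\ell)$. Thus
\begin{equation}\label{f5}
(\ell/s)\,V^*S_z\Theta V=\beta+O_\preceq(\eps).
\end{equation}

{\bf Step 2: The inverse of $M$.} By \eqref{factor} and \eqref{DB}, $M^{-1}=\diag(\mathbf L,\widetilde{\mathbf L}^*)(\mathcal D+\mathcal B\mathcal Z)^{-1}M_0^*$. Hence $\mathcal G=\mathcal L(\mathcal D+\mathcal B\mathcal Z)^{-1}\mathcal R$, where
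\[
\mathcal L=\begin{bmatrix}s^{-1}V^*\mathbf L&0\\0&\omega\ell\,V^*\widetilde{\mathbf L}^*\end{bmatrix},\qquad
\mathcal R=\begin{bmatrix}\ell\,\mc^*V&y^*\md V/(\omega s)\\-\ell\,y\td V&\mc V/(\omega s)\end{bmatrix}.
\]
By \eqref{nf1}, \eqref{f3} and \eqref{f4},
\[
\mathcal L=\diag\big(V^*\md/(\omega s),\ \ell V^*\td\big)+O_\preceq(\eps)\preceq1 .
\]
The off-diagonal blocks of $\mathcal R$ are $O_\preceq(1)$ by \eqref{f4}. Its diagonal blocks may be large. Nevertheless $\mathcal Z\mathcal R\preceq\eps$, by \eqref{f3}, \eqref{f4} and $\|\mathcal Z\|\le C\eps$. Also $(\mathcal D-1)\mathcal R\preceq\eps$, because $\md\mc^*V=\mc^*\td V$ and $\td\mc V=\mc\md V$. Since $\|(\mathcal D+\mathcal B\mathcal Z)^{-1}\|\le2$, it follows that $(\mathcal D+\mathcal B\mathcal Z)^{-1}\mathcal R=\mathcal R+O_\preceq(\eps)$, and so $\mathcal G=\mathcal L\mathcal R+O_\preceq(\eps)$.

The off-diagonal blocks of $\mathcal L\mathcal R$ are given by \eqref{f4}. The diagonal blocks are given by \eqref{f5}, since $L_z\mc^*=\mc^*\tL_z=S_z\Theta$. The limiting matrix has determinant $(|\beta|^2+\alpha)^{nj}=1$.
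\end{proof}

We return to the matrices $V_j$ of Proposition \ref{intrep}, and put $q_j(z)=(\ell/s)^{2j}P_z^{V_j}/P_z$.

\begin{proposition}\label{schur}
On an enlarged probability space, $V_1,\dots,V_k$ are good. For $j\le k$ and $|z|\le R\ell$ we have $q_j(z)=1+O_\preceq(\eps)$ and $1/q_j(z)\preceq1$.
\end{proposition}

\begin{proof}
{\bf Step 1: A crude lower bound.} We show that
\begin{equation}\label{crude}
1/q_j(z)\preceq\eps^{-j}.
\end{equation}
Condition on $V=V_{j-1}$, and write $v=v_j$, $w=z_j$ and $D=K_w^V$. Applying \eqref{jacobi} and \eqref{inverse} to $A^V$, we get
\[
\frac{q_j(z)}{q_{j-1}(z)}\ge\big(s^{-2}\,v^*K_z^Vv\big)\big(r\ell^2\,v^*\tK^V_zv\big).
\]
Here $v=D^{1/2}g$, with $g$ conditioned as in Lemma \ref{sphere}. The matrix $s^{-2}D^{1/2}K_z^VD^{1/2}$ has trace $1+O(\eps)$ and norm at most $\eps^2$. By Lemma \ref{sphere}(iii), the reciprocal of the first factor is $O_\preceq(1)$.

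For the second factor, $\omega\tL_zL_w=\sum_{a,b\ge0}z^aw^bZ_{a+b+1}$ differs from $Z_1$ by at most $C\eps/\ell$ in Hilbert--Schmidt norm. By \eqref{nf2} and $\alpha\ge\eps$, the matrix $r\ell^2K_w^{1/2}\tK_zK_w^{1/2}$ therefore has norm at most $C\eps^2$ and trace at least $\eps/2$. Its eigenvalues are those of $r\ell^2\tK_z^{1/2}K_w\tK_z^{1/2}$. So \eqref{rank} and Weyl's inequalities, used twice, show that the $i$-th largest eigenvalue of $B=r\ell^2D^{1/2}\tK_z^VD^{1/2}$ is at least the $(i+4k)$-th largest eigenvalue of that matrix. Hence there is $0\le B'\le B$ with $\|B'\|\le C\eps^2$ and $\Tr B'\ge\eps/4$. By Lemma \ref{sphere}(iii), the reciprocal of the second factor is $O_\preceq(1/\eps)$. This proves \eqref{crude}.

{\bf Step 2: Consequences of goodness.} Suppose that $V_j$ is good, and let $\mathcal G$ be the matrix of Lemma \ref{forms} for $n=1$, $\mathbf w=z$ and $Y=\omega$. Then $q_j(z)=\det\mathcal G=1+O_\preceq(\eps)$. The probability that $q_j(z)<\frac12$ is thus $O(\eps^p)$ for every $p$. With \eqref{crude} and H\"older's inequality this gives $1/q_j(z)\preceq1$. By Cramer's rule, $\mathcal G^{-1}\preceq1$.

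{\bf Step 3: Induction.} Suppose that $V=V_j$ is good, which is no condition if $j=0$, and put $z=z_{j+1}$. Given everything constructed so far, let $(v,\tau)\in V^\perp\times\C^j$ be Gaussian with density proportional to $e^{-\mathcal Q}$, where
\[
\mathcal Q=\|A_zv-V\tau\|^2+r\|v\|^2 .
\]
The covariance of $v$ is $K_z^V$, so conditioning on $\|v\|=1$ turns $v$ into $v_{j+1}$. Define
\[
x=\mc^*(A_zv-V\tau)+\omega\md v,\qquad\text{equivalently}\qquad v=\Theta(V\tau+zv)+K^{1/2}x .
\]
This is the new column of \eqref{good}, and $(\tau,z)$ is the new column of $T$.

We estimate the covariances of $x$ and $\tau$ before the conditioning. By \eqref{cd}, $\|x\|^2\le\mathcal Q$, so the covariance $\Sigma$ of $x$ satisfies $\Sigma\le1$. Conditioning on $\tau=0$ can only decrease a covariance. For $\tau=0$ we have $v=L_zx$ and $\mathcal Q=\|x\|^2+\|Z(z)x\|^2$, with $x$ ranging over a subspace of codimension $j$. Hence $\Tr\Sigma\ge N-j-\|Z(z)\|_2^2$, and
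\[
\|1-\Sigma^{1/2}\|_2^2\le\Tr(1-\Sigma)\le C .
\]
Next, $\mathcal Q=\|K_z^{-1/2}(v-K_zA_z^*V\tau)\|^2+r\|\tK_z^{1/2}V\tau\|^2$. Minimizing over $v\in V^\perp$, we find that the inverse covariance of $\tau$ is
\[
rV^*\tK_zV+V^*A_zK_zV\,(V^*K_zV)^{-1}\,V^*K_zA_z^*V=\ell^{-2}\big(\mathcal G_{22}\mathcal G_{12}^{-1}\mathcal G_{11}-\mathcal G_{21}\big),
\]
where we used \eqref{inverse}. Up to sign, the bracket is a Schur complement of $\mathcal G$. So the covariance of $\tau$ has norm at most $\ell^2\|\mathcal G^{-1}\|\preceq\ell^2$.

The space $V^\perp\times\C^j$ has dimension $N$. By polar decomposition we can therefore write $(v,\tau)$ as a linear function of a standard Gaussian vector $g'\in\C^N$ in such a way that $x=\Sigma^{1/2}g'$. Then $\|v\|^2=g'^*Dg'$, where $D$ has the eigenvalues of $K_z^V$. After conditioning on $\|v\|=1$, Lemma \ref{sphere}(ii) gives
\[
\tau\preceq\ell,\qquad x-g'\preceq1,\qquad g'^*Bg'-\Tr B\preceq\|B\|_2 .
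\]
For an earlier column $g_a$ of $g$ it also gives $g_a^*Bg'\preceq\|B\|_2$, since $B^*g_a\preceq\|B\|_2$. Appending $g'$ to $g$ and $x-g'$ to $\xi$ shows that $V_{j+1}$ is good.
\end{proof}

\section{Proofs of Ginibre statistics}\label{sec4}

\subsection{Proof of Theorem \ref{thmA}}\label{proofA}

Let $\mathrm du$ be the Haar probability measure on $\mathcal U(k)$, $\mathrm dh=\prod_i\mathrm dh_{ii}\prod_{i<j}\mathrm d^2h_{ij}$ and $c_k=\prod_{j<k}j!$. In the coordinates \eqref{polar},
\[
\mathrm dY=c_k^{-1}\pi^{k(k+1)/2}s^{-k^2}\dd h\dd u,\qquad\text{and}\qquad \int e^{-\frac12\Tr h^2}\dd h=(2\pi)^{k/2}\pi^{k(k-1)/2}=:C_k .
\]
Insert this and $P_{z_j}^{V_{j-1}}=(s/\ell)^{2(j-1)}q_{j-1}(z_j)P_{z_j}$ into \eqref{rep}. Collecting the powers of $s$ and $\ell$, we obtain the identity
\begin{equation}\label{final}
\ell^{2k}R_N^{(k)}(z_1,\dots,z_k)=\frac{|\Delta(\zeta)|^2}{\pi^kc_kC_k}\int_{\mathcal U(k)}\int_{h>-rs}I(u,h)\dd h\dd u,
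\end{equation}
where
\[
I(u,h)=\E\bigg[\prod_{j=1}^k\frac{\sqrt{2\pi}\,sf_j}{q_{j-1}(z_j)}\cdot\Big(\frac\ell s\Big)^{2k^2}\,\frac{e^{kr-\Tr Y^*Y}\det M^{V_k}(\mathbf z,Y)}{\prod_jP_{z_j}}\bigg].
\]
By Lemma \ref{sphere}(i), Lemma \ref{dualdet}(ii) and Proposition \ref{schur},
\[
|I(u,h)|\le Ce^{-\|h\|_2}\,\E\prod_j\frac{q_k(z_j)}{q_{j-1}(z_j)}\le Ce^{-\|h\|_2}.
\]
For bounded $h$ we use in addition \eqref{jacobi}, Lemma \ref{dualdet}(i) and Lemma \ref{forms}. Since $\alpha|\zeta_j|^2+2(\Re\beta\zeta_j)^2=|\zeta_j|^2+\Re(\beta^2\zeta_j^2)$, they give
\[
I(u,h)=\exp\Big\{-\Tr\bar\zeta\zeta-\Re(\beta^2\Tr\zeta^2)-\tfrac12\Tr h^2+\Tr h(\beta\zeta+\bar\beta u^*\bar\zeta u)+\alpha\Tr(u^*\bar\zeta u\zeta)\Big\}+o(1).
\]
Both estimates are uniform in $A$, $u$ and $\zeta$. So, up to $o(1)$, we may replace $I$ in \eqref{final} by this exponential and integrate over all Hermitian $h$. The Gaussian integral produces the factor $C_k\exp\{\Re(\beta^2\Tr\zeta^2)+|\beta|^2\Tr(u^*\bar\zeta u\zeta)\}$. As $\alpha+|\beta|^2=1$, we arrive at
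\[
\ell^{2k}R_N^{(k)}(z_1,\dots,z_k)=\frac{|\Delta(\zeta)|^2e^{-\Tr\bar\zeta\zeta}}{\pi^kc_k}\int_{\mathcal U(k)}e^{\Tr(u^*\bar\zeta u\zeta)}\dd u+o(1).
\]
By the Harish-Chandra--Itzykson--Zuber formula \cite{IZ}, the last integral equals $c_k\det[e^{\zeta_i\overline{\zeta_j}}]/|\Delta(\zeta)|^2$. This proves the theorem. \qed

\subsection{Proof of Corollary \ref{jordan}}

We return to the normalization \eqref{model}.

\begin{lemma}\label{simple}
At every bulk point, $\alpha\ge r\Tr K^2/\Tr K$. A bulk point is $\eps$-regular if
\[
r\|K\|_2\ge\eps^{-1},\qquad \ell\le\tfrac12\eps\sqrt r,\qquad\alpha\ge\eps .
\]
\end{lemma}

\begin{proof}
Put $W=\tK^{1/2}K^{1/2}$. By \eqref{cd}, $\Tr K\Theta=\Tr(K^{1/2}\mc^*W)$, and $\|K^{1/2}\mc^*\|_2^2=\Tr K-r\Tr K^2$. The Cauchy--Schwarz inequality gives $a_1^2\le\|W\|_2^2\Tr K/\Tr K^2$, which is the first claim.

The matrices $K^{1/2}$, $\tK^{1/2}$ and $\Theta$ have norm at most $r^{-1/2}$, so $\sqrt r\ell\|W\|\le\ell/\sqrt r$. Moreover $\Theta K^{1/2}=\mc^*W$, $\Theta^2=\mc^*W\mc^*$ and $\|W\|_2\le1/(\ell\sqrt r)$. Hence for $m\ge2$ each of the two terms of $a_m^2$ is at most $r^{1-m}\ell^{-2}$, and $\ell^ma_m\le\sqrt2\,(\ell/\sqrt r)^{m-1}\le\eps^{m-1}$.
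\end{proof}

\begin{proof}[Proof of Corollary \ref{jordan}]
(i) Let $|z_0|=1$. The matrix $J_N$ is a rank one perturbation of the cyclic shift, whose eigenvalues are the $N$-th roots of unity. For the cyclic shift and $N^{-2}\le r\le1$, the traces of $rK$, $r^2K^2$ and $r^2K\tK$ are all of order $N\sqrt r$. The perturbation changes them by $O(1)$. So \eqref{saddle} has a solution with $\sqrt r\asymp t$, and there the three traces are of order $Nt$. Thus $r\|K\|_2\to\infty$, $r/\ell^2\ge r^2\Tr K\tK\to\infty$, and $\alpha$ is bounded below. Apply Lemma \ref{simple} and Theorem \ref{thmA}.

(ii) At $z_0=0$, on each block, $K$ and $\tK$ are diagonal with entries $1/(1+r)$, except that the first entry of $K$ and the last entry of $\tK$ equal $1/r$. Also $\Theta=J_p^*/(1+r)$ on each block, so $\Tr K\Theta^m=0$ and $\alpha=1$. Equation \eqref{saddle} gives $t/p\le r\le2t/p$. It follows that $r\|K\|_2\ge\sqrt n$, $\sqrt r\|\tK^{1/2}K^{1/2}\|\le1$, and
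\[
a_1^2\ge n,\qquad a_m^2\le n(2+pr)\le3n\ \ (m<p),\qquad a_p^2\le np/t,\qquad a_m=0\ \ (m>p).
\]
So the origin is $\eps$-regular with $\eps^2=3/(n\,t^{1/(p-1)})$, once this number is at most $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}(i)}

We may assume that $\gamma>1$. For $z\in\C$ and any $r>0$, define $K,\tK,\Theta$ from $A=X_0-z$ as before, and put
\[
U_r(z)=\frac1N\log\det(A^*A+r),\qquad \Phi_r=\partial_rU_r=\frac1N\Tr K,\qquad\Psi_r=-r\partial_r\Phi_r=\frac rN\Tr K^2 .
\]
Write $\partial=\partial_z$. From $\partial K=\Theta K$ we get $\partial\Phi_r=N^{-1}\Tr K\Theta$ and $\partial\bar\partial U_r=rN^{-1}\Tr K\tK$. Differentiating the latter in $r$ gives $\partial\bar\partial\Phi_r$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{derivs}
0\le\partial\bar\partial U_r\le\Psi_r,\qquad|\partial\Phi_r|^2\le\frac{\Phi_r\Psi_r}r,\qquad|\partial\bar\partial\Phi_r|\le\frac{\Psi_r}r,\qquad|\partial\Psi_r|\le\frac{2\Psi_r}{\sqrt r}.
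\end{equation}
Since $U_r(z)-\log|z|^2\to0$ at infinity, $\int_\C\partial\bar\partial U_r=\pi$.

Let $r(z)$ solve $\Phi_r(z)=1/t$ at bulk points, and put $r(z)=0$ elsewhere. The bulk is an open subset of $\{|z|\le2\}$, on which $r(z)\le t$ is smooth. There put $\rho(z)=1/(\pi N\ell^2)$ and $U(z)=U_{r(z)}(z)-r(z)/t$. Implicit differentiation gives $\partial r=r\,\partial\Phi_r/\Psi_r$. Hence, with the right-hand sides evaluated at $r=r(z)$ after differentiation,
\begin{equation}\label{rho}
\nabla U=\nabla U_r,\qquad \pi\rho=\partial\bar\partial U=\partial\bar\partial U_r+\tfrac14|\nabla r|\,|\nabla\Phi_r| .
\end{equation}
Fix $0<\delta<1$ and put $r_*=N^{-1+\delta}$, $\psi=N^{-\delta/10}$ and
\[
\Omega_N=\big\{z:\ r(z)>r_*,\ \ \Psi_{r(z)}(z)\ge\psi,\ \ \rho(z)\ge N^{-\delta/2}\big\}.
\]

{\bf Step 1: Points of $\Omega_N$ are regular.} On $\Omega_N$ we have $r^2\|K\|_2^2=Nr\Psi_r\ge N^{9\delta/10}$ and $r/\ell^2=\pi N\rho r\ge N^{\delta/2}$. By Lemma \ref{simple}, $\alpha\ge t\psi$, and for large $N$ every point of $\Omega_N$ is $N^{-\delta/5}$-regular. So Ginibre statistics hold on $\Omega_N$. The case $k=1$ shows that the expected number of eigenvalues in $\Omega_N$ is $(1+o(1))N\int_{\Omega_N}\rho$.

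{\bf Step 2: A flux identity.} For $x>0$ let $E_x=\{r(z)>x\}=\{\Phi_x>1/t\}$. Its closure is a compact subset of the bulk, and by Sard's theorem it has a smooth boundary for almost every $x$. On this boundary $\nabla U=\nabla U_x$. The divergence theorem and \eqref{derivs} give
\[
\pi\int_{E_x}\rho=\int_{E_x}\partial\bar\partial U_x\ \ge\ \pi-\int_{\{r(z)\le x\}}\Psi_x .
\]
For $x\ge r_*$ we have $E_x\subset E_{r_*}$. Integrating against $\mathrm dx/x$ over $[r_*,1]$, we obtain
\[
\pi\log\frac1{r_*}\cdot\Big(1-\int_{E_{r_*}}\rho\Big)\le\int_\C\big(\Phi_{\max(r(z),r_*)}(z)-\Phi_1(z)\big)\dd^2z .
\]
The integrand is at most $1/t$ everywhere, and at most $(|z|-1)^{-4}$ for $|z|>1$. Hence
\begin{equation}\label{mass}
\int_{E_{r_*}}\rho\ \ge\ 1-\frac{(1+\delta)^2/t+C_\delta}{(1-\delta)\log N}.
\end{equation}

{\bf Step 3: The other two conditions.} The bulk points with $\rho<N^{-\delta/2}$ have $\rho$-mass $o(1)$. Let $F$ be the subset of $E_{r_*}$ on which $\Psi_{r(z)}(z)<\psi$. By \eqref{derivs}, \eqref{rho} and the coarea formula,
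\[
\pi\int_F\rho\le C\psi+\frac14\int_{r_*}^1\bigg(\int_{\partial E_x}\mathbf 1_{\{\Psi_x<\psi\}}\,|\nabla\Phi_x|\,|\mathrm dz|\bigg)\dd x .
\]
Take a smooth $\chi\ge0$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\chi_x(z)=\chi(\Psi_x(z)/\psi)\,\chi(|z|/2)$. By \eqref{derivs}, $|\nabla\chi_x|\le C/\sqrt x$. We apply the divergence theorem on the complement of $E_x$, where $\Phi_x\le1/t$. The inner integral is at most
\[
\int_{\partial E_x}\chi_x|\nabla\Phi_x|\,|\mathrm dz|=\int_{\C\setminus E_x}\operatorname{div}(\chi_x\nabla\Phi_x)\le\frac Cx\big(\psi+\sqrt{\psi/t}\,\big).
\]
Therefore $\int_F\rho\le C\sqrt{\psi/t}\,\log N\to0$. With \eqref{mass},
\[
\liminf_{N\to\infty}\int_{\Omega_N}\rho\ \ge\ 1-\frac{(1+\delta)^2}{(1-\delta)\gamma}.
\]
Letting $\delta$ tend to zero slowly with $N$ completes the proof. \qed

\section{From Poisson to Ginibre: the critical processes}\label{sec5}

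\subsection{Renormalization of the noise}

\begin{proposition}\label{RG}
For each $N$, let $\sigma>0$ and $\xi_1,\dots,\xi_N\in\C$ be deterministic. Assume that for some $n_0\ge0$ and $C_0$, independent of $N$:

(a) $\xi_a\to\xi_a^\infty\in\C$ for every fixed $a$;

(b) $a/C_0\le|\xi_a|^2\le C_0a$ for $n_0<a\le N$;

(c) $\mu_N:=\sum_{a>n_0}|\xi_a|^{-2}-\sigma^{-2}\to\mu\in[-\infty,\infty)$.

\noindent Then the eigenvalue point process of $\diag(\xi_1,\dots,\xi_N)+\sigma G$ converges in law, and the limit depends only on $(\xi_a^\infty)$, $n_0$ and $\mu$. If $\mu=-\infty$, the limit is $\sum_a\delta_{\xi^\infty_a}$.
\end{proposition}

\begin{proof}
Fix $R\ge1$, and let $\mathcal H$ be the Hilbert space of square integrable holomorphic functions on $\{|\zeta|<R\}$. Increasing $n_0$, and changing $\mu$ accordingly, we may assume that $|\xi_a|\ge2R$ for $a>n_0$. Choose a constant $\mu^*\ge\sup_N\mu_N$, and put
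\[
\Lambda_n=\sum_{n_0<a\le n}|\xi_a|^{-2},\qquad\sigma_n^{-2}=\Lambda_n-\mu_N,\qquad\bar\sigma_n^{-2}=\Lambda_n-\mu^*-1 .
\]
Below, $n\le N$ exceeds a large constant, and no constant depends on $n$ or $N$. By (b), $\Lambda_n\asymp\log n$. Hence
\begin{equation}\label{sigmas}
\sigma_N=\sigma,\qquad \sigma_n^2\le\bar\sigma_n^2\asymp\frac1{\log n},\qquad\bar\sigma_n^2-\sigma_n^2\ge\frac c{\log^2n}.
\end{equation}
With $D_n=\diag(\xi_1,\dots,\xi_n)$, define for an $n\times n$ matrix $W$
\[
\mathcal F_n[W](\zeta)=\frac{\det(D_n+W-\zeta)}{\prod_{n_0<a\le n}(\xi_a-\zeta)},\qquad F_n=\mathcal F_n[\sigma_nG]\in\mathcal H .
\]
Here $G$ has size $n$. The zeros of $F_N$ are the eigenvalues in the disk.

{\bf Step 1: A priori bounds.} The law of $G$ is invariant under multiplication by a phase. By subharmonicity, $\E|\mathcal F_n[vG](\zeta)|^4$ and $\E\log|\mathcal F_n[vG](\zeta)|$ are therefore nondecreasing in $v\ge0$. By \eqref{duality} with $k=2$ and $z_1=z_2$,
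\[
\E|\mathcal F_n[vG](\zeta)|^4=\frac1{\pi^4v^8}\int_{\C^{2\times2}}\prod_{i=1}^2e^{-y_i/v^2}Q(y_i)\dd Y,
\]
where $y_1,y_2$ are the eigenvalues of $Y^*Y$ and
\[
Q(y)=\prod_{a\le n_0}(|\xi_a-\zeta|^2+y)\prod_{n_0<a\le n}\Big(1+\frac y{|\xi_a-\zeta|^2}\Big).
\]
Since $\sum_{a>n_0}|\xi_a|^{-3}\le C$, we have $\sum_{m<a\le n}|\xi_a-\zeta|^{-2}\le\Lambda_n-\Lambda_m+C\le\bar\sigma_n^{-2}-1$ for a suitable constant $m$. So $e^{-y/\bar\sigma_n^2}Q(y)\le C(1+y)^me^{-y}$, and
\begin{equation}\label{L4}
\sup_{|\zeta|<R}\big\|\mathcal F_n[vG](\zeta)\big\|_{L^4}\le C\log n\qquad\text{for }0\le v\le\bar\sigma_n .
\end{equation}
In the other direction, $\E\log|F_n(\zeta)|\ge\sum_{a\le n_0}\log|\xi_a-\zeta|$. Averaging over the disk and using Jensen's inequality gives $\E\log\|F_n\|\ge-C$. With \eqref{L4} we conclude that
\begin{equation}\label{logF}
\E\,\big|\log\|F_n\|\big|\le C\log\log n .
\end{equation}

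{\bf Step 2: Removing one diagonal entry.} Split $G$ into its upper left block $G'$ of size $n-1$, its corner entry $g$, and the remaining parts $b^t$ and $b'$ of its last row and column. Let $F=\mathcal F_{n-1}[\sigma_nG']$, and let $\mathcal A(\zeta)$ be the adjugate of $D_{n-1}+\sigma_nG'-\zeta$ divided by $\prod_{n_0<a<n}(\xi_a-\zeta)$. Then
\[
F_n=F+\frac{\sigma_ngF-\sigma_n^2\,b^t\mathcal Ab'}{\xi_n-\zeta}.
\]
On the other hand, with an independent copy $G''$ of $G'$, we may realize $F_{n-1}$ as $\mathcal F_{n-1}[\sigma_nG'+w_nG'']$, where
\[
w_n=\sqrt{\sigma_{n-1}^2-\sigma_n^2}=\frac{\sigma_{n-1}\sigma_n}{|\xi_n|}=\frac{\sigma_n^2}{|\xi_n|}+O(n^{-3/2}).
\]
By \eqref{sigmas} and \eqref{L4}, the polynomial $w\mapsto\mathcal F_{n-1}[\sigma_nG'+wG''](\zeta)$ is bounded in $L^4$ by $C\log n$ on the disk $|w|\le c/\log n$. By Cauchy's estimates, its linear coefficient $\Tr(\mathcal AG'')$ has norm at most $C\log^2n$, and its terms of higher degree at $w=w_n$ have total norm at most $Cn^{-1}\log^3n$. Given $G'$, the fourth absolute moment of $\Tr(\mathcal AG'')$ is $2\|\mathcal A\|_2^4$, and that of $b^t\mathcal Ab'$ is at most $C\|\mathcal A\|_2^4$. Therefore
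\[
F_n=F+H+E,\qquad(1+\sigma_ng/\xi_n)F_{n-1}=F+H'+E',
\]
where
\[
H=\frac{\sigma_ng}{\xi_n}F-\frac{\sigma_n^2}{\xi_n}\,b^t\mathcal Ab',\qquad H'=\frac{\sigma_ng}{\xi_n}F+\frac{\sigma_n^2}{|\xi_n|}\Tr(\mathcal AG'').
\]
In $L^4(\mathcal H)$, the terms $H,H'$ have norm $O(n^{-1/2}\log^2n)$, and $E,E'$ have norm $O(n^{-1}\log^3n)$. Given $G'$, all four are centered. Moreover $H$ and $H'$ have the same conditional second moments: the covariance of each is
\[
|\xi_n|^{-2}\big(\sigma_n^2F(\zeta)\overline{F(\zeta')}+\sigma_n^4\Tr\mathcal A(\zeta)\mathcal A(\zeta')^*\big),
\]
and the moments without conjugation vanish.

Let $\phi:\mathcal H\to\mathbb R$ be bounded by $M$ together with its first three derivatives. Let $\kappa$ be an independent complex random variable with $\E|\kappa|^4\le C$. Taylor expansion at $\kappa F$ gives
\begin{equation}\label{onestep}
\big|\E\phi(\kappa F_n)-\E\phi\big(\kappa(1+\sigma_ng/\xi_n)F_{n-1}\big)\big|\le CMn^{-4/3}.
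\end{equation}

{\bf Step 3: Comparison of scales.} Let $\mathcal T$ be the set of smooth real functions $\varphi$ on $\mathcal H\setminus\{0\}$ which are invariant under multiplication by nonzero complex numbers and satisfy $\|\varphi^{(j)}(F)\|\le\|F\|^{-j}$ for $0\le j\le3$. Let $\varphi\in\mathcal T$ and $n<n'\le\min(n^2,N)$. Put $\phi(F)=\varphi(F)\chi(n^{1/10}\|F\|^2)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then $M\le Cn^{3/20}$.

With independent standard Gaussians $g_a$, put $\kappa=\prod_{n<a\le n'}(1+\sigma_ag_a/\xi_a)$. By \eqref{sigmas}, $\sum_{n<a\le n'}\sigma_a^2|\xi_a|^{-2}\le C$. So $\kappa$ and its partial products have bounded fourth moments. Also $\E\log|\kappa|\ge0$, whence $\E|\log|\kappa||\le C$. Summing \eqref{onestep} from $n'$ down to $n+1$, we get
\[
|\E\phi(F_{n'})-\E\phi(\kappa F_n)|\le Cn^{-1/6}.
\]
By \eqref{logF} and Markov's inequality, replacing $\phi$ by $\varphi$ costs $O(\log\log n/\log n)$, and $\varphi(\kappa F_n)=\varphi(F_n)$. Summing over the scales $n,n^2,n^4,\dots$ up to $N$, we obtain
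\begin{equation}\label{cauchy}
\sup_{\varphi\in\mathcal T}|\E\varphi(F_N)-\E\varphi(F_n)|\le C\,\frac{\log\log n}{\log n}.
\end{equation}

{\bf Step 4: Passage to the limit.} For fixed $n$, by (a) and (c), $F_n$ converges almost surely in $\mathcal H$ as $N\to\infty$ to a nonzero function $F_n^\infty$. Its law depends only on the limiting data. By \eqref{cauchy}, $\E\varphi(F_N)$ converges to $\lim_n\E\varphi(F_n^\infty)$ for every $\varphi\in\mathcal T$.

Let $\Pi_m$ be the orthogonal projection onto the closed span of the monomials of degree above $m$. A fixed multiple of $\varphi_m(F)=\|\Pi_mF\|^2/\|F\|^2$ belongs to $\mathcal T$ for all $m$. So \eqref{cauchy} implies $\lim_m\lim_N\E\varphi_m(F_N)=0$, and the laws of $F_N/\|F_N\|$ are tight in $\mathcal H$. The class $\mathcal T$ contains a nonzero multiple of every real polynomial in the matrix entries of the projection onto $\C F$. These functions determine the law of a random line. Hence the line $\C F_N$ converges in law. By Hurwitz's theorem, so does the zero set of $F_N$ in the open disk. If $\mu=-\infty$, then $F_n^\infty=\prod_{a\le n_0}(\xi_a^\infty-\zeta)$ for every $n$, which identifies the limit. Since $R$ is arbitrary, the proof is complete.
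\end{proof}

\subsection{Proof of Theorem \ref{thmB}(ii)}

We have $h^2\sim\pi/(\nu N)$, and $(X-z_0)/h=\diag(\xi_a)+\sigma G$ with $\sigma^2=t/(Nh^2)\sim\nu t/\pi$. Order the $\xi_a$ by modulus, breaking ties in a fixed way. Then (a) holds, and $(\xi_a^\infty)$ enumerates $\mathbb Z+\mathrm i\mathbb Z$. The additional zero entries of $X_0$ give points with $|\xi_a|^2\asymp N$. So (b) holds with $n_0=1$, and $\sum_{a>1}|\xi_a|^{-2}\le\pi\log N+C$, with constants depending on $\delta$ and $\nu$. Since $\nu\gamma<1$, we get $\mu_N\to-\infty$. Apply Proposition \ref{RG}. \qed

\subsection{Proof of Theorem \ref{thmC}}

The rescaled matrix has the eigenvalue law of $\diag(\xi_a)+\sigma G$, where $\sigma^2=\pi\varrho_0t$ and the points $\xi_a=\sqrt{\pi\varrho_0N}(\theta_a-z_0)$ are ordered by modulus. Their intensity is
\[
\pi^{-1}\varrho\big(z_0+\xi/\sqrt{\pi\varrho_0N}\big)/\varrho_0 .
\]
It is bounded, and it tends to $1/\pi$ when $|\xi|=o(\sqrt N)$. Put $S(r)=\sum_a(|\xi_a|^2+r)^{-1}$. Then $\lambda_N=\E S(1)-\sigma^{-2}$.

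{\bf Step 1: The case $\lambda<\infty$.} The points $\xi_a$ converge in law to a Poisson process of intensity $1/\pi$. Jointly with them, $S(1)-\E S(1)$ converges to the compensated Poisson integral of $(1+|\xi|^2)^{-1}$, because the points with $|\xi|>R$ contribute a variance of at most $C/R^2$.

The function $x\mapsto\mathbb P(|\theta_1-z_0|^2\le x)$ is comparable to $\min(x,1)$. Represent uniform order statistics as ratios of partial sums of exponential variables. The law of large numbers then shows that the best constant $C_0$ in (b), with $n_0=0$, is tight.

By Skorokhod's theorem, every subsequence has a further subsequence along which we may assume that the $\xi_a$, $S(1)-\E S(1)$ and $C_0$ converge almost surely. Then
\[
\mu_N=\lambda_N+\big(S(1)-\E S(1)\big)+\sum_a\frac1{|\xi_a|^2(1+|\xi_a|^2)}
\]
converges too, since the terms of the last sum are at most $C_0^2/a^2$. The joint law of the limits $(\xi_a^\infty)$ and $\mu$ depends only on $\lambda$, and $\mu=-\infty$ if $\lambda=-\infty$. Proposition \ref{RG}, applied conditionally on the points, gives the convergence and (i).

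{\bf Step 2: The case $\lambda=+\infty$.} The function $-r\partial_r\E S(r)=r\,\E\sum_a(|\xi_a|^2+r)^{-2}$ is bounded, and it tends to $1$ when $r=o(N)$. Let $\bar r$ solve $\E S(\bar r)=\sigma^{-2}$. Then $\log\bar r\ge c\lambda_N\to\infty$ and $\bar r\le N\sigma^2=o(N)$. The variance of $S(r)$ is at most $C/r$. By monotonicity, with probability tending to one the equation $S(r)=\sigma^{-2}$, which is \eqref{saddle}, has a solution $r$, and $r/\bar r\to1$ in probability.

Next, in probability,
\[
\bar r\sum_a\frac1{(|\xi_a|^2+\bar r)^2}\to1,\qquad \sqrt{\bar r}\sum_a\frac{\overline{\xi_a}}{(|\xi_a|^2+\bar r)^2}\to0 .
\]
Indeed, the variances are $O(1/\bar r)$, and the means converge by dominated convergence after the substitution $\xi=\sqrt{\bar r}\,x$. The sums of absolute values have bounded means, so the same limits hold with $r$ in place of $\bar r$. Since $K=\tK$, this says that $r\Tr K\tK=r\Tr K^2\to1$ and $\sqrt r\Tr K\Theta\to0$. Hence $\ell\to1$, $\alpha\to1$, $r\to\infty$ and $r\|K\|_2\to\infty$ in probability.

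By Lemma \ref{simple} and Theorem \ref{thmA}, the correlation functions given $X_0$ converge locally uniformly, in probability, to those of the Ginibre process. The counts of that process in bounded sets have exponential moments, so convergence in law follows. This proves (ii).

{\bf Step 3: Continuity.} Let $\lambda^{(j)}\in\mathbb R$ tend to $\lambda\in[-\infty,\infty]$. Fix $\varrho$, $z_0$ and a metric for weak convergence. By Step 1 we can choose increasing $N_j$ and $t_j\le1/j$ such that $\lambda_{N_j}=\lambda^{(j)}$ and the law of the rescaled eigenvalue process is within $1/j$ of that of $\Xi_{\lambda^{(j)}}$. Steps 1 and 2, applied along $N_j$, show that these eigenvalue processes converge in law to $\Xi_\lambda$. This proves (iii). \qed

\end{document}
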